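# Sharp criteria for blow-up in critical Schrödinger equations on closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Robert and Vétois proved that perturbations of $\Delta_gu+h_0u=u^{(n+2)/(n-2)}$, $n\ge4$, have positive solutions blowing up at any point where $\varphi=h_0-c_n\mathrm{Scal}_g$ and $\nabla\varphi$ both vanish. We show that for $C^1$ perturbations the condition $\varphi\ge0$ is enough, on every closed manifold, and that a single sequence blows up on the whole set $\{\varphi\ge0\}$. This is the exact converse of Druet's compactness theorem. We also show that the Robert–Vétois condition is necessary when the energy is bounded, for any manifold, number of bubbles and weak limit.

## 1. Results

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge4$. Put
$$\Delta_g=-\operatorname{div}_g\nabla,\quad p=\tfrac{n+2}{n-2},\quad m=\tfrac{n-2}2,\quad c_n=\tfrac{n-2}{4(n-1)},\quad L_g=\Delta_g+c_n\mathrm{Scal}_g .$$
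Throughout, $h_0\in C^1(M)$ and $\Delta_g+h_0$ is coercive. A *blowing-up sequence* for $h_0$ consists of potentials $h_k\to h_0$ in $C^1(M)$ and functions $u_k\in C^2(M)$ such that
$$\Delta_gu_k+h_ku_k=u_k^p,\qquad u_k>0,\qquad \max_Mu_k\to\infty .$$
Its *energy* is $\int_Mu_k^{p+1}$. A point $\xi$ is a *blow-up point* if $\sup_{B_r(\xi)}u_k\to\infty$ for all $r>0$. Set
$$\varphi_{h_0}=h_0-c_n\mathrm{Scal}_g,\qquad \varphi_{h_0,u_0}=\begin{cases}\varphi_{h_0}&n\ne6,\\ \varphi_{h_0}-2u_0&n=6.\end{cases}$$

### Previously known results

**(K1)** (Druet [4]; see also [7].) If $\varphi_{h_0}<0$ on $M$, there is no blowing-up sequence. No energy bound is assumed here.

**(K2)** (Druet [3, 5].) If a blowing-up sequence has bounded energy and weak limit $u_0$, then $\varphi_{h_0,u_0}$ vanishes at a blow-up point of a subsequence. Moreover $u_0\equiv0$ if $n\in\{4,5\}$.

**(K3)** (Robert–Vétois [15, Theorems 1.2 and 1.3].) Let $h_0\in C^\nu(M)$, $1\le\nu\le\infty$. Let $u_0\equiv0$, or let $n\ge6$ and let $u_0$ be a positive solution for $h_0$. If
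$$\varphi_{h_0,u_0}(\xi_0)=0\quad\text{and}\quad\nabla\varphi_{h_0,u_0}(\xi_0)=0,\tag{1.1}$$
then some bounded-energy sequence, with $h_k\to h_0$ in $C^\nu$ and weak limit $u_0$, blows up at $\xi_0$.

These results leave two questions.

The first is whether blow-up can occur when $\varphi_{h_0}$ is positive somewhere but (1.1) holds nowhere. Chen–Wei–Yan [2] for $n\geq5$ and Vétois–Wang [17] for $n=4$ found examples of unbounded energy, notably for a fixed constant potential on the round sphere. Their constructions rely on rotational symmetry. Constructions without symmetry, such as Premoselli's towers [10], concern limits $h_0$ satisfying (1.1).

The second is whether the gradient condition in (1.1) is necessary when the energy is bounded. This is stated as expected in [15], following [5, §2.5]. It is proved in [15, Theorem 14.1] under three additional assumptions: $M$ is locally conformally flat, there is only one bubble, and $u_0\equiv0$. The later results [11, 13], which treat sign-changing solutions, constrain the value of $\varphi_{h_0}$.

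To my knowledge both questions were open in general.

### New results

**Theorem A.** *Suppose that $K=\{\varphi_{h_0}\ge0\}$ is nonempty. Then there is a blowing-up sequence for $h_0$, with $h_k$ and $u_k$ smooth, such that every point of $K$ is a blow-up point and $u_k\to0$ locally uniformly on $M\setminus K$. Its energy tends to infinity.*

**Theorem B.** *Let a blowing-up sequence have bounded energy and weak limit $u_0$. After passing to a subsequence, (1.1) holds at some blow-up point. If $n\ge6$, it holds at every blow-up point.*

Combining these with (K1)–(K3) gives exact criteria.

**Corollary C.**

1. *A blowing-up sequence for $h_0$ exists if and only if $\max_M\varphi_{h_0}\ge0$.*
2. *For $h_0,\nu,u_0$ as in (K3), a bounded-energy blowing-up sequence with $h_k\to h_0$ in $C^\nu$ and weak limit $u_0$ exists if and only if (1.1) holds at some point. For $n\ge6$, the possible blow-up points are exactly the solutions of (1.1).*
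3. *For $n\neq6$, bounded-energy blow-up is possible if and only if $0$ is a critical value of $\varphi_{h_0}$.*

By Theorem B, the divergence of the energy in Theorem A cannot be avoided in general. The last sentence of Theorem B fails for $n=4,5$, by the examples of Premoselli–Thizy [12]. Theorem A concerns the $C^1$ topology of (K1) and (K2); it makes no claim for finer topologies or for a fixed potential.

**Methods.** For Theorem A we place chains of bubbles along closed geodesics of the Jacobi metric $\varphi g$, which we create by a $C^1$-small change of $\varphi$. Closing recurrent geodesics by a conformal perturbation is a known idea; see Rifford [14]. The use of the number of bubbles as a parameter, with weighted sup norms, follows Wei–Yan [18] and [2]. We solve the reduced equations only on a symmetric model. On $M$, the Lagrange multipliers turn out to be small enough to be absorbed into $h_k$. For Theorem B we combine Obata's identity [9] with the Pohozaev identity for the trace-free Ricci tensor (Schoen [16]).

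## 2. Reduction of Theorem A to closed geodesics

**Lemma 2.1.** *Let $K\neq\emptyset$ and $\varepsilon>0$. There are a smooth $\varphi$ with $\|\varphi-\varphi_{h_0}\|_{C^1}<\varepsilon$ and a finite disjoint union $\Gamma\subset\{\varphi>0\}$ of embedded closed geodesics of $\varphi g$, of rational $\varphi g$-lengths, such that $K$ lies in the $\varepsilon$-neighbourhood of $\Gamma$.*

*Proof.* Smooth $\varphi_{h_0}$ and add a small constant chosen by Sard's theorem. This gives a smooth $\varphi_1$, within $\varepsilon/2$ of $\varphi_{h_0}$ in $C^1$, which is positive on $K$ and has $0$ as a regular value.

For an immersed curve $\gamma$ in $\{\varphi_1>0\}$ with $g$-curvature vector $\kappa_\gamma$, put
$$D_\gamma=2\varphi_1\kappa_\gamma-(\nabla\varphi_1)^\perp .$$
Up to parametrization, $\gamma$ is a geodesic of $\varphi_1g$ exactly when $D_\gamma=0$.

The flow of $\nabla_t\dot x=\frac12\nabla\varphi_1$ preserves the compact regular energy level $\{(x,v):|v|^2=\varphi_1(x)\}$, of dimension $2n-1$, and its Liouville measure. The orbits meeting $\{v=0\}$ form a smooth image of an $n$-dimensional manifold, hence a null set. By Poincaré recurrence, almost every orbit is therefore recurrent and has nowhere vanishing velocity. Along such an orbit $D=0$.

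Take such an orbit $x(\cdot)$ starting near a given point of $K$. For a small fixed $\tau$ there are $t_j\to\infty$ with $x(t_j+\cdot)\to x$ in $C^\infty[0,\tau]$. In a chart, interpolate over $[0,\tau]$ from $x(t_j+\cdot)$ to $x$ with a fixed cutoff, and then follow $x|_{[\tau,t_j]}$. This produces smooth closed immersed curves in $\{\varphi_1>0\}$ with $\sup|D|\to0$.

Do this near each point of a finite $\varepsilon/2$-net of $K$. Since $n\ge3$, an arbitrarily $C^2$-small perturbation makes the curves embedded and disjoint. Call their union $\Gamma$. Then $\sup|D_\Gamma|$ is as small as we wish.

For $z$ normal to $\Gamma$, set
$$\varphi_2(\exp z)=\varphi_1(\exp z)+\zeta(|z|/s)\langle D_\Gamma,z\rangle,$$
where $\zeta$ is a fixed cutoff equal to $1$ near $0$. For $s$ small, $\|\varphi_2-\varphi_1\|_{C^1}\le C\sup|D_\Gamma|$, with $C$ depending only on $\zeta$. On $\Gamma$ we have $(\nabla\varphi_2)^\perp=2\varphi_2\kappa_\Gamma$, so $\Gamma$ is geodesic for $\varphi_2g$.

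Finally, multiply $\varphi_2$ by a function that is $C^1$-close to $1$ and constant near each component of $\Gamma$, so as to make the lengths rational. ∎

**Proposition 2.2.** *Let $\Gamma$ be a finite disjoint union of embedded closed geodesics of $(M,g)$ with rational lengths. Let $\varphi$ be smooth and equal to $1$ near $\Gamma$, with $L_g+\varphi$ coercive. Then there are smooth $q_k\to0$ in $C^1$ and smooth $u_k>0$ with*
$$(L_g+\varphi+q_k)u_k=u_k^p .$$
*They blow up at every point of $\Gamma$, tend to $0$ locally uniformly off $\Gamma$, and have energy tending to infinity.*

*Proof of Theorem A.* For $\Lambda>0$, conformal covariance reads
$$\big(L_{\Lambda^{p-1}g}+\Lambda^{1-p}\varphi\big)(u/\Lambda)=\Lambda^{-p}(L_g+\varphi)u.\tag{2.1}$$
Apply Lemma 2.1 with $\varepsilon=1/j$, where $j$ is large enough that $L_g+\varphi$ is coercive. Choose a smooth $\Lambda>0$ with $\Lambda^{p-1}=\varphi$ near $\Gamma$. Apply Proposition 2.2 to $\Lambda^{p-1}g$ and $\Lambda^{1-p}\varphi$, and return to $g$ by (2.1).

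A sufficiently late term of the resulting sequence is a pair $(h_j,u_j)$ with the following properties:

- $\|h_j-h_0\|_{C^1}<2/j$, and the energy is at least $j$;
- $\sup_{B_{2/j}(\xi)}u_j\ge j$ for all $\xi\in K$;
- $u_j\le1/j$ on the compact set $\{\varphi_{h_0}\le-1/j\}$, which is disjoint from $\Gamma$.

These pairs form the required sequence. ∎

Sections 3–5 prove Proposition 2.2.

## 3. A gluing lemma

### 3.1 Setting

Use Fermi coordinates $(s,z)\in\mathbb R\times\mathbb R^{n-1}$ along $\Gamma$, built from parallel orthonormal normal frames. Going around a component of length $\ell$ changes them by $(s,z)\mapsto(s+\ell,Oz)$, with $O\in O(n-1)$. Thus $e=ds^2+|dz|^2$ is a well-defined flat metric on a thin tube $\mathcal T=\{|z|<r_0\}$, $r_0<1/2$. Since $\Gamma$ is geodesic, $g-e$ and its first derivatives vanish on $\Gamma$.

Let $d=1/k\to0$, where $k$ runs through integers for which all the lengths are multiples of $d$. The *centres* $x_i$ are the points of $\Gamma$ with $s\in d\mathbb Z$. Let $y$ denote the $e$-Euclidean coordinates centred at $x_i$, and put
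$$B_i=\{|y|<d/4\},\quad A_i=\{d/8\le|y|<d/4\},\quad r=\min_i\operatorname{dist}(\cdot,x_i),\quad\rho=\operatorname{dist}(\cdot,\Gamma).$$

We consider operators $P=\Delta_{g_d}+h_d$ with smooth coefficients that satisfy the following, uniformly in $d$.

**(P1)** The metric $g_d$ is equivalent to $g$, and $P$ is coercive. Its Green function satisfies $0<G\le C\operatorname{dist}^{2-n}$ and $|\nabla_xG|\le C\operatorname{dist}^{1-n}$.

**(P2)** On $\mathcal T$, $|h_d|\le C$ and $|\nabla^j(g_d-e)|\le Cr^{2-j}$ for $j\le2$.

Let $P^*$ be the formal adjoint of $P$ for the measure $dy$. By (P2),
$$|(P-\Delta_e)f|+|(P^*-\Delta_e)f|\le C\sum_{j\le2}r^j|\nabla^jf|\quad\text{on }\mathcal T.\tag{3.1}$$

Let $U_1(Y)=\alpha(1+|Y|^2)^{-m}$ with $\alpha=(n(n-2))^{m/2}$, so that $\Delta_eU_1=U_1^p$. Put $c_*=\int_{\mathbb R^n}U_1^2$ if $n\ge5$, and $c_*=8|S^3|$ if $n=4$. Define
$$t_0=c_*^{-1}(n-2)^2\alpha^2|S^{n-1}|\sum_{j\ge1}j^{2-n}.$$
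For $t\in[t_0/2,2t_0]$, set
$$\lambda=\begin{cases}(d^2/t)^{1/(n-4)}&n\ge5,\\ \exp(-t/d^2)&n=4,\end{cases}\qquad\delta=\lambda d,\qquad\theta=\delta+r,$$
$$H=\delta^md^{2-n},\qquad I=H^2d^{n-2}=\lambda^{n-2}.$$
All constants and all terms $o(1)$ as $d\to0$ are uniform in $t$ and $i$.

On $B_i$ let $U=\delta^{-m}U_1(y/\delta)$, $Z_0=\delta\,\partial_\delta U$, and $Z_l=d\,\partial_{y_l}U$ for $1\le l\le n$. Then $\Delta_eZ_l=pU^{p-1}Z_l$, and
$$U\asymp H(d/\theta)^{n-2},\qquad U^{p-1}\asymp\delta^2\theta^{-4},\qquad\theta^j|\nabla^jZ_l|\le CH(d/\theta)^{n-1}\quad(j\le2).\tag{3.2}$$

Fix a radial cutoff $0\le\chi_0\le1$, supported in $\{|Y|<1/4\}$ and equal to $1$ on $\{|Y|\le1/8\}$. Put $\chi=\chi_0(y/d)$. For $a=(a_{il})$ write $|a|=\max|a_{il}|$, and define
$$W=\chi U,\qquad q_a=\chi\Big(a_{i0}+\sum_{l\ge1}a_{il}\frac{y_l}d\Big)\quad\text{on each }B_i,$$
with $W=q_a=0$ elsewhere. Then
$$\|q_a\|_{C^1}\le C|a|/d.\tag{3.3}$$

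Define the projections $\pi_{il}f=I^{-1}\int_{B_i}f\chi Z_l\,dy$ for $0\le l\le n$.

We have $\delta^2=tI$ if $n\ge5$, and $\delta^2\log(1/\lambda)=tI$ if $n=4$. Hence $\int_{B_i}U^2=(c_*t+o(1))I$, while $\int_{A_i}U^2=O(d^2I)$. Use oddness and integrate by parts in the identities $2UZ_0=-(n-2)U^2-y\cdot\nabla U^2$ and $2UZ_l=d\,\partial_lU^2$. For $l\ge1$ this gives
$$\begin{aligned}\pi_{i0}W&=c_*t+o(1),&\pi_{i0}(q_aW)&=(c_*t+o(1))a_{i0},\\ \pi_{il}W&=0,&\pi_{il}(q_aW)&=-\tfrac12(c_*t+o(1))a_{il}.\end{aligned}\tag{3.4}$$

### 3.2 Norms

Let $\sigma$ be either of the exponents
$$\sigma_0=n-\tfrac{25}8,\qquad\sigma_1=\begin{cases}n-\frac92&n\ge5,\\ \frac14&n=4.\end{cases}$$
In both cases $0<\sigma<n-3$, and $\sigma\ge m$ if $n\ge7$. Define
$$\omega=\begin{cases}H(d/\theta)^{1/4}&\theta\le d,\\ H(d/\theta)^\sigma&\theta\ge d,\end{cases}$$
$$\|f\|=\sup_M\frac{|f|}\omega,\qquad[f]=\max_{i,l}|\pi_{il}f|,\qquad\|f\|_*=\|\theta^2f\|+[f].$$
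From (3.2) and $d^2\lambda^{4-n}\le C$ we get
$$[f]\le Cd^2\|f\|,\qquad\theta^2U\le CH\ \text{ on }B_i,\qquad\|\theta^2W\|\le C(d^2+\lambda^{1/4}).\tag{3.5}$$
We also have
$$\epsilon_d:=\lambda^{1/2}+\sup_M\theta^2\omega^{p-1}\to0.\tag{3.6}$$
Indeed, $H^{p-1}=\lambda^2d^{-2}$, so the supremum is at most $\lambda^2$ if $\sigma\ge m$. If $\sigma<m$, it is at most $C(\lambda/d)^2d^{2\sigma/m}$; in that case $n\le6$, so $\lambda\le Cd$. For $n=4$, $\epsilon_d$ is smaller than every power of $d$.

### 3.3 The linear problem

Put $\mathcal L=P-pW^{p-1}$. Integration by parts, (3.1), (3.2) and the equation for $Z_l$ give
$$\pi_{il}(\mathcal L\phi)=I^{-1}\int_{A_i}\phi\,\Delta_e(\chi Z_l)\,dy+O\big((d^2+\lambda^2)\|\phi\|\big)=O(\|\phi\|).\tag{3.7}$$

**Lemma 3.1.** *For small $d$ and $f\in C^0(M)$, there is a unique pair $(\phi,a)$, with $\phi\in W^{2,2n}(M)$, such that*
$$\mathcal L\phi+q_aW=f,\qquad\phi(x_i)=0,\quad\nabla\phi(x_i)=0\quad\text{for all }i.$$
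*It satisfies $\|\phi\|+|a|\le C\|f\|_*$.*

*Proof.* We first show that
$$\|P^{-1}f\|\le C\|\theta^2f\|.\tag{3.8}$$
We have
$$\theta^{-2}\omega\le CHd^\sigma(d+\rho)^{-2-\sigma}+CHd^{1/4}\theta^{-9/4}\sum_i\mathbf 1_{B_i},$$
and we use the standard bound
$$\int_{\mathbb R^N}|x-x'|^{2-N}(b+|x'|)^{-2-\gamma}dx'\le C(b+|x|)^{-\gamma},\qquad0<\gamma<N-2 .$$
For the first term, integrating the kernel in $s$ leaves $C|z-z'|^{3-n}$. The bound with $N=n-1$ and $\gamma=\sigma$ then gives $CHd^\sigma(d+\rho)^{-\sigma}\le C\omega$. Points $x'$ at distance bounded below from $x$ contribute at most a constant times the total mass, which is $O(Hd^\sigma)$.

For the second term, boundedly many balls $B_i$ lie within distance $d$ of $x$. Each contributes $O(\omega(x))$, by the bound with $N=n$ and $\gamma=1/4$. On each remaining ball $\operatorname{dist}(x,\cdot)^{2-n}$ is comparable to a constant, and both terms have mass $\asymp Hd^{n-2}$. These balls are therefore controlled by the first term. This proves (3.8).

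Now let $(\phi,a)$ be a solution. By (3.4) and (3.7), $|a|\le C([f]+\|\phi\|)$. By (3.8), (3.5) and (3.2),
$$\|\phi\|\le C\|f\|_*+o(1)|a|+C\|(\delta/\theta)^2\phi\|.$$

Suppose the asserted estimate fails. Then along a sequence $d\to0$ we have $\|\phi\|=1$, $\|f\|_*\to0$ and $|a|\le C$. The last inequality gives a centre $x_i$ and a point with $|y|\le C\delta$ at which $|\phi|\ge c\,\omega$.

By elliptic estimates, a subsequence of $\lambda^{1/4}H^{-1}\phi(\delta Y)$ converges in $C^1_{\rm loc}(\mathbb R^n)$ to a function $\tilde\phi\not\equiv0$ with
$$\Delta_e\tilde\phi=pU_1^{p-1}\tilde\phi,\qquad|\tilde\phi|\le C(1+|Y|)^{-1/4},\qquad\tilde\phi(0)=0,\quad\nabla\tilde\phi(0)=0.$$
Since $\tilde\phi$ decays, it is the Newtonian potential of the right-hand side. Iterating this improves the decay to $|Y|^{2-n}$, so $\nabla\tilde\phi\in L^2$. By nondegeneracy of the bubble [1], $\tilde\phi$ is a linear combination of $mU_1+Y\cdot\nabla U_1$ and the $\partial_lU_1$. The conditions at $0$ force $\tilde\phi\equiv0$, a contradiction.

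The constraints and the unknowns $a_{il}$ are equal in number, so the problem is Fredholm of index zero. The estimate gives uniqueness, and hence existence. ∎

### 3.4 The nonlinear problem

Put $N(\phi)=(W+\phi)_+^p-W^p-pW^{p-1}\phi$ and
$$\begin{aligned}F(\phi,q)&=(P+q)(W+\phi)-(W+\phi)_+^p\\&=F(0,0)+\mathcal L\phi+qW+q\phi-N(\phi).\end{aligned}$$

**Lemma 3.2.** *If $\|\phi\|,\|\phi'\|\le R$, then $\|N(\phi)-N(\phi')\|_*\le C_R\,\epsilon_d\|\phi-\phi'\|$.*

*Proof.* We bound $N'(\phi)=p\big((W+\phi)_+^{p-1}-W^{p-1}\big)$. Outside the balls $B_i$, $\theta^2|N'(\phi)|\le C_R\epsilon_d$ by (3.6). On $B_i$,
$$|N'(\phi)|\le C_RU^{p-2}\omega\le C_R\lambda^2\theta^{-2}(d/\theta)^{1/4}.\tag{3.9}$$
For $|y|\le c_Rd$ we have $W=U\ge2|\phi|$, and the first inequality follows from the mean value theorem. On the rest of $B_i$ it holds because $U\asymp\omega\asymp H$. The second inequality follows from (3.2) and $n\ge4$.

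Thus $\theta^2|N'(\phi)|\le C_R\lambda^{7/4}$ on $B_i$, and
$$I^{-1}\int_{B_i}|N'(\phi)|\,\omega\,|Z_l|\,dy\le C_R\lambda^2\int_{|Y|<1}(\lambda+|Y|)^{-n-3/2}dY\le C_R\lambda^{1/2}.$$
Integrating along the segment from $\phi'$ to $\phi$ finishes the proof. ∎

**Lemma 3.3.** *Let $\phi_*,q_*$ be continuous functions, depending on $d$, such that $\|\phi_*\|$ and $\|F(\phi_*,q_*)\|_*$ are bounded and $\sup|q_*|\to0$. For small $d$ there is $(\phi,a)$ with*
$$F(\phi_*+\phi,\,q_*+q_a)=0,\qquad\|\phi\|+|a|\le C\|F(\phi_*,q_*)\|_*.$$

*Proof.* The equation is
$$\mathcal L\phi+q_aW=-F(\phi_*,q_*)-q_*\phi-q_a(\phi_*+\phi)+N(\phi_*+\phi)-N(\phi_*).$$
By (3.5), $\|q_*\phi\|_*\le C\sup|q_*|\,\|\phi\|$ and $\|q_a\psi\|_*\le Cd^2|a|\,\|\psi\|$. Together with Lemma 3.2, this shows that the right-hand side has Lipschitz constant $o(1)$ on bounded sets of pairs $(\phi,a)$. Apply Lemma 3.1 and the contraction principle, iterating from $(0,0)$. ∎

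## 4. An exact periodic chain

Write $\omega_0$ for the weight with $\sigma=\sigma_0$.

**Lemma 4.1.** *For small $d=1/k$ there are $t\in[t_0/2,2t_0]$ and a smooth positive solution $V=W+\phi_0$ of*
$$\Delta_eV+V=V^p\quad\text{on }\mathbb R\times\{|z|<1/2\}$$
*which is $d$-periodic in $s$, radial in $z$, and satisfies*
$$\sum_{j\le2}\theta^j|\nabla^j\phi_0|\le C\omega_0.\tag{4.1}$$

*Proof.* Give $S^{n-1}$ an $O(n-1)$-invariant metric that is flat on the unit ball about a pole. We apply Section 3 on the product $(\mathbb R/\mathbb Z)\times S^{n-1}$, with $\Gamma$ the circle over that pole, $P=\Delta+1$ and $\sigma=\sigma_0$.

*Step 1: a solution with one multiplier.* Here $F(0,0)=W+(\Delta_eW-W^p)$. The bracket is supported in the annuli $A_i$, where it is $O(Hd^{-2})$ and its gradient is $O(Hd^{-3})$. By (3.4) and (3.5), $\|F(0,0)\|_*\le C$.

Lemma 3.3 with $\phi_*=q_*=0$ gives $(\phi_0,a)$ with $F(\phi_0,q_a)=0$ and $\|\phi_0\|+|a|\le C$. Each iterate in that lemma is continuous in $t$ and invariant under $s\mapsto s+d$, $s\mapsto-s$ and $O(n-1)$. For fixed $d$ the iterates converge uniformly in $t$. Hence $V=W+\phi_0$ is invariant, $a_{il}=0$ for $l\ge1$, and $a_{i0}=b(t)$ is independent of $i$ and continuous in $t$.

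*Step 2: removing the multiplier.* Let $S(Y)=\alpha|Y|^{2-n}$, and let $e_1$ be the unit vector along the axis. The function $\tilde V(Y)=V(dY)/H$ solves
$$\Delta_e\tilde V=-d^2(1+q_a)\tilde V+\lambda^2\tilde V_+^p$$
and is locally bounded off $\mathbb Ze_1$.

Any subsequential limit $V_\infty$ as $d\to0$, with $t$ allowed to vary, is periodic and harmonic off $\mathbb Ze_1$. It equals $S+O(|Y|^{-1/4})$ near $0$ and tends to zero far from the axis. Removal of singularities and the maximum principle give
$$V_\infty=\sum_{j\in\mathbb Z}S(\cdot-je_1).$$

On $A=\{1/8\le|Y|\le1/4\}$, the rescaled functions $W/H$ and $Z_0/H$ converge smoothly to $\chi_0S$ and $mS$. By (3.7) and Green's formula,
$$\begin{aligned}\pi_{i0}(\Delta_eW-W^p+\mathcal L\phi_0)\ \longrightarrow\ &m\int_AV_\infty\Delta_e(\chi_0S)\\
=\ &m\int_{|Y|=1/8}\big(V_\infty\partial_{|Y|}S-S\,\partial_{|Y|}V_\infty\big)\\
=\ &-m(n-2)\alpha|S^{n-1}|\,(V_\infty-S)(0)=-c_*t_0 .\end{aligned}$$
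The projections of $q_a\phi_0$ and $N(\phi_0)$ are $o(1)$. So $\pi_{i0}F(\phi_0,q_a)=0$ and (3.4) give
$$b(t)=t_0/t-1+o(1),$$
uniformly in $t$. By the intermediate value theorem, $b(t)=0$ for some $t$. For this $t$ we have $PV=V_+^p$ and $V(x_i)>0$, so $V$ is positive and smooth.

*Step 3: derivatives.* We have $(\Delta_e+1)\phi_0=f_0$, where
$$f_0=V^p-W^p-F(0,0)=O(\theta^{-2}\omega_0).$$
Interior estimates on balls of radius $\theta/10$ give $|\nabla\phi_0|\le C\omega_0/\theta$. Then (3.9) and (3.5) give
$$\nabla f_0=pV^{p-1}\nabla\phi_0+N'(\phi_0)\nabla W-\nabla F(0,0)=O(\theta^{-3}\omega_0).$$
Schauder estimates yield (4.1). ∎

## 5. Proof of Proposition 2.2

Fix $t=t(d)$ as in Lemma 4.1, and use the norms with $\sigma=\sigma_1$. In view of (3.3), we want a solution with $|a|=o(d)$.

**Step 1: conformal normal coordinates at all centres.** By Lee–Parker [8] (see [15, §3.2]), there are $\Lambda_i>0$, uniformly bounded in every $C^j$, with $\Lambda_i(x_i)=1$ and $\nabla\Lambda_i(x_i)=0$, such that $g_i=\Lambda_i^{p-1}g$ satisfies
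$$\det g_i=1+O(|y|^5),\qquad\mathrm{Scal}_{g_i}=O(|y|^2)$$
in its normal coordinates at $x_i$. In our flat coordinates $y$, the Christoffel symbols of $g_i$ vanish at $x_i$. Its exponential map therefore reads $\Theta_i(y)=y+O(|y|^3)$.

Let $\tilde\chi$ be a cutoff at scale $d$, supported in $\{|y|<d/2\}$ and equal to $1$ on $\{|y|\le d/3\}$. Near each $x_i$ put
$$\Lambda=1+\tilde\chi\,(\Lambda_i-1),\qquad\Psi(y)=y+\tilde\chi\,(\Theta_i(y)-y),$$
and let $\Lambda=1$ and $\Psi=\mathrm{id}$ elsewhere. Then $|\nabla^j(\Lambda-1)|\le Cr^{2-j}$ for $j\le2$, and $|\nabla^j(\Psi-\mathrm{id})|\le Cr^{3-j}$ for $j\le3$. In particular, $\Psi$ is a diffeomorphism for small $d$. Define
$$g_d=\Psi^*(\Lambda^{p-1}g),\qquad P=L_{g_d}+(\Lambda^{1-p}\varphi)\circ\Psi .$$
These bounds give (P2). Property (P1) follows by (2.1) from the same property of the fixed operator $L_g+\varphi$.

On $B_i$, the $y$ are now conformal normal coordinates for $g_d$, and $(\Lambda^{1-p}\varphi)\circ\Psi=1+O(|y|^2)$. Since $W$ is radial on $B_i$, (3.5) gives
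$$|(P-\Delta_e-1)W|\le C|y|^2U\le CH\le C\omega_0\quad\text{on }B_i.\tag{5.1}$$

**Step 2: transplanting the chain.** By its symmetries, $V$ is a well-defined function on $\mathcal T$. Let $\eta(|z|)\ge0$ be a fixed cutoff, supported in $\mathcal T$ and equal to $1$ near $\Gamma$. Put
$$\phi_1=\eta\phi_0,\qquad E=F(\phi_1,0)=P(\eta V)-(\eta V)^p .$$
Near $\Gamma$ we have $E=(P-\Delta_e-1)(W+\phi_0)$, which is $O(\omega_0)$ by (5.1), (3.1) and (4.1). Elsewhere $\theta\asymp1$, and the same bound follows from (4.1) and (3.6). Thus $|E|\le C\omega_0$ on $M$.

Since $0<\sigma_0-\sigma_1<2$, the definition of the weights and (3.5) show that
$$|f|\le\omega_0\quad\Longrightarrow\quad\|f\|_*\le Cd^{\sigma_0-\sigma_1}=\begin{cases}Cd^{11/8}&n\ge5,\\ Cd^{5/8}&n=4.\end{cases}\tag{5.2}$$

If $n\ge5$, apply Lemma 3.3 with $\phi_*=\phi_1$ and $q_*=0$. It gives $|a|\le Cd^{11/8}$, so $q=q_a$ satisfies $\|q\|_{C^1}\le Cd^{3/8}$.

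**Step 3: a correction when $n=4$.** Here $p=3$, $I=H\delta$ and $|E|\le CH(d/\rho)^{7/8}$. Let $\psi=-P^{-1}E$, which is smooth. By (P1),
$$\|\psi\|_{C^1}\le CHd^{7/8}\sup_x\int_M\operatorname{dist}(x,\cdot)^{-3}\rho^{-7/8}\le CHd^{7/8}.$$
For the last inequality, integrate first in $s$. This leaves $\int_{|z'|<1}|z-z'|^{-2}|z'|^{-7/8}dz'$ in $\mathbb R^3$, which is bounded.

Let $\kappa=\pi_{i0}(3W^2)/\pi_{i0}(W)$, which does not depend on $i$. Since $\int U^3\le C\delta=CI/H$, we have $|\kappa|\le C/H$. So $q_*=\kappa\psi$ satisfies $\|q_*\|_{C^1}\le Cd^{7/8}$. Now
$$F(\phi_1+\psi,q_*)=(\kappa W-3W^2)\psi+q_*(\phi_1+\psi)-\big(N(\phi_1+\psi)-N(\phi_1)\big).$$

We have $|\phi_1|+|\psi|\le C\omega_0$. By Lemma 3.2, the third term has $\|\cdot\|_*$-norm $O(\epsilon_d)$, which is smaller than every power of $d$. By (5.2), the second has norm $O(d^{7/8+5/8})$. For the first term, (3.2) gives
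$$\|\theta^2(\kappa W-3W^2)\psi\|\le C\sup_{B_i}\big(d^2+(\delta/\theta)^2\big)(\theta/d)^{1/4}\le C(d^2+\lambda^{1/4}).$$

All projections of $\kappa W-3W^2$ vanish, by oddness and the choice of $\kappa$. When computing $\pi_{il}$ of the first term, we may therefore replace $\psi$ by $\psi-\psi(x_i)=O(Hd^{7/8}|y|)$. Since $|y||Z_l|\le CdU$,
$$[(\kappa W-3W^2)\psi]\le CI^{-1}Hd^{15/8}\int_{B_i}(H^{-1}U^2+U^3)\le Cd^{15/8}.$$
Hence $\|F(\phi_1+\psi,q_*)\|_*\le Cd^{3/2}$. Lemma 3.3 gives $|a|\le Cd^{3/2}$, so $q=q_*+q_a$ satisfies $\|q\|_{C^1}\le Cd^{1/2}$.

**Step 4: conclusion.** For every $n\ge4$ we have found smooth $q\to0$ in $C^1$ and $u=W+O(\omega)$ with $(P+q)u=u_+^p$.

On each set $\{|y|\le\delta\}$ we have $\omega=o(U)$, so $u\ge U/2$ there. Since $P+q$ is coercive, $u$ is positive, and therefore smooth. The same lower bound shows that $u(x_i)\to\infty$ uniformly in $i$, and that the energy is at least $c/d$. On compact sets disjoint from $\Gamma$, $u\le C\omega\to0$ by (3.6).

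By (2.1), $\hat u=\Lambda\,(u\circ\Psi^{-1})$ solves $(L_g+\varphi+\hat q)\hat u=\hat u^p$, where $\hat q=\Lambda^{p-1}(q\circ\Psi^{-1})\to0$ in $C^1$. This proves Proposition 2.2, and with it Theorem A. ∎

## 6. A local obstruction to bounded-energy blow-up

The notation of Sections 3–5 is no longer in force. We often omit the index $k$. For points $x_i$ and scales $\mu_i\to0$, $1\le i\le J$, put
$$U_i=\Big(\frac{\mu_i}{\mu_i^2+\operatorname{dist}(x_i,\cdot)^2}\Big)^m,\qquad r=\min_i\operatorname{dist}(x_i,\cdot),\qquad\mu=\max_i\mu_i .$$
Let $\ell=|\log\mu|$ if $n=4$, and $\ell=1$ otherwise. Let $\beta\equiv0$ if $n\le6$, and $\beta(t)=\min(1,t^{-1/(n-2)})$ if $n\ge7$.

**Proposition 6.1.** *Let $D$ be a small geodesic ball centred at $\xi_0$, and suppose $x_i\to\xi_0$ for all $i$. Let $w=w_k\in C^2(D)$ be positive and satisfy*
$$L_gw+\Phi_kw=w^p+R_k(x,w),\qquad w\le C\sum_iU_i,\qquad\int_Dw^2\ge c\,\mu^2\ell .$$
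*Assume that $\Phi_k\to\Phi$ in $C^1(\overline D)$, and that $R_k$ is $C^1$ with*
$$|R_k|+|\nabla_xR_k|+t|\partial_tR_k|\le Ct\beta(t)\qquad(t>0).$$
*Then $\Phi(\xi_0)=0$ and $\nabla\Phi(\xi_0)=0$.*

*Proof.* Fix $\eta\in C_c^\infty(D)$ with $0\le\eta\le1$ and $\eta=1$ near $\xi_0$. Put $\psi=w^{-2/(n-2)}$.

**Step 1: elementary bounds.** Since $w^{p-1}\le Cr^{-2}$, we have $|\Delta_gw|\le Cr^{-2}w$. Harnack's inequality and gradient estimates give $|\nabla w|\le Cw/r$ on $\operatorname{supp}\eta$. Outside any fixed neighbourhood of $\xi_0$, Schauder estimates also give
$$|\nabla w|+|\nabla^2w|\le Cw\le C\mu^m\quad\text{on }\operatorname{supp}\eta.\tag{6.1}$$

We have $U_i\le C\mu_i^m(\mu_i+r)^{-2m}$. Splitting $D$ according to the nearest centre gives, for $a>0$ and $b>-n$,
$$\int_Dw^ar^b\le C\sum_i\mu_i^{ma}\int_0^1(\mu_i+s)^{-2ma}s^{n-1+b}\,ds .$$
In particular,
$$\int_Dw^2\le C\mu^2\ell,\qquad\int_D\psi w^2r^{-2}\le C\mu\ell,\qquad\int_D\psi^{-1}w^2r^2\le C\mu^3\ell.\tag{6.2}$$

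We need two further facts about the first two integrals.

- Inserting the factor $\beta(w)$ improves their bounds by a factor $\mu^{1/2}$.
- Outside a fixed neighbourhood of $\xi_0$ they are $O(\mu^{n-2})=o(\mu^2\ell)$ and $O(\mu^{n-3})=o(\mu\ell)$ respectively. In particular, $w^2/\int_Dw^2$ converges to the Dirac mass at $\xi_0$.

**Step 2: the trace-free Ricci tensor.** Let $\tilde g=\psi^{-2}g$, and let a circle denote the trace-free part. Define
$$T=w^2\,\mathrm{Ric}_{\tilde g}^\circ=w^2\big(\mathrm{Ric}_g^\circ+(n-2)\psi^{-1}(\nabla^2\psi)^\circ\big).\tag{6.3}$$
Put $f(x,t)=\Phi_kt-R_k(x,t)$ and $\mathcal F(x,t)=\int_0^tf(x,t')\,dt'$. Both are evaluated at $t=w$ below. The equation says that $c_n\mathrm{Scal}_{\tilde g}=1-w^{-p}f$.

The conformal covariance of the divergence on trace-free symmetric tensors and the contracted Bianchi identity give
$$\operatorname{div}_gT=\tfrac{n-2}{2n}\,w^{p+1}\nabla\mathrm{Scal}_{\tilde g}.$$
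This is legitimate because $w\in W^{3,q}_{\rm loc}$ for all $q<\infty$. Therefore
$$\begin{aligned}-\tfrac n{2(n-1)}\operatorname{div}_gT&=w\nabla_xf+(w\,\partial_tf-pf)\nabla w\\&=\nabla\big(wf-(p+1)\mathcal F\big)+(p+1)\nabla_x\mathcal F.\end{aligned}\tag{6.4}$$

**Step 3: an Obata estimate.** By (6.3) and the first line of (6.4), on $\operatorname{supp}\eta$ we have
$$\langle T,\nabla^2\psi\rangle\ge c\,\psi w^{-2}|T|^2-C\psi w^2,\qquad|\operatorname{div}T|\le Cw^2r^{-1}\big(r+|\Phi_k|+\beta(w)\big).$$
Also $|\nabla\psi|\le C\psi/r$. Integrate $\eta^2\langle T,\nabla^2\psi\rangle$ by parts. The term containing $\nabla\eta$ is $O(\mu^{n-3})$ by (6.1). Using Step 1, we obtain
$$\begin{aligned}\int\eta^2\psi w^{-2}|T|^2&\le C\int_D\psi w^2r^{-2}\big(r+|\Phi_k|+\beta(w)\big)+C\mu^{n-3}\\&\le C\big(|\Phi(\xi_0)|+o(1)\big)\mu\ell .\end{aligned}$$
The Cauchy–Schwarz inequality and the third bound in (6.2) now give
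$$\int\eta\,r\,|T|\le C\big(|\Phi(\xi_0)|^{1/2}+o(1)\big)\mu^2\ell.\tag{6.5}$$
By (6.1), the part of this integral outside any fixed neighbourhood of $\xi_0$ is $o(\mu^2\ell)$.

**Step 4: vector fields that are conformal at every centre.** Let $X$ be a smooth vector field supported in the interior of $\{\eta=1\}$, with $\nabla X(\xi_0)=\tau\,\mathrm{Id}$ for some $\tau\in\mathbb R$. Put $\kappa=|\nabla^2X(\xi_0)|$. We construct $X_k=X+Y_1+\dots+Y_J$ such that
$$\nabla X_k(x_i)=\tau\,\mathrm{Id}\ \text{ for all }i,\qquad\|Y_j\|_{C^2}\le C\kappa+o(1),\qquad\|Y_j\|_{C^1}=o(1).$$

Work in normal coordinates $y$ at $x_0:=\xi_0$. Suppose that $X'=X+Y_1+\dots+Y_{j-1}$ has been constructed, with $\nabla X'=\tau\,\mathrm{Id}$ at $x_0,\dots,x_{j-1}$. Let $s=\min_{0\le i<j}|x_j-x_i|$, which tends to $0$. If $s=0$, take $Y_j=0$.

Otherwise, $Q=\nabla X'(x_j)-\tau\,\mathrm{Id}$ satisfies $|Q|\le(C\kappa+o(1))s$. Take
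$$Y_j(y)=-\zeta\big((y-x_j)/s\big)\,Q(y-x_j),$$
where $\zeta$ is a fixed cutoff, supported in the ball of radius $1/2$ and equal to $1$ near $0$. This field vanishes near the earlier points, has covariant derivative $-Q$ at $x_j$, and obeys the stated bounds. This completes the induction.

It follows that $X_k\to X$ in $C^1$. Comparing with the nearest centre, we also get
$$|\nabla X_k-\tau\,\mathrm{Id}|\le\big(C\kappa+C_X\operatorname{dist}(\cdot,\xi_0)+o(1)\big)\,r .$$
Since $T$ is trace-free, Step 3 yields
$$\Big|\int\langle T,\nabla X_k\rangle\Big|\le\big(C\kappa|\Phi(\xi_0)|^{1/2}+o(1)\big)\mu^2\ell.\tag{6.6}$$

**Step 5: conclusion.** The second line of (6.4) gives
$$\int\langle T,\nabla X_k\rangle=\frac{2(n-1)}{n(n-2)}\int\big(2\Phi_k\operatorname{div}X_k+n\langle\nabla\Phi_k,X_k\rangle\big)w^2+O\Big(\int_Dw^2\beta(w)\Big).$$
Divide by $\int_Dw^2\asymp\mu^2\ell$ and let $k\to\infty$. By Step 1 and (6.6),
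$$\big|2\tau\Phi(\xi_0)+\langle\nabla\Phi(\xi_0),X(\xi_0)\rangle\big|\le C\kappa\,|\Phi(\xi_0)|^{1/2}.$$

First take $X=\frac12\nabla\operatorname{dist}(\xi_0,\cdot)^2$ near $\xi_0$. Then $X(\xi_0)=0$, $\tau=1$ and $\kappa=0$, so $\Phi(\xi_0)=0$. The right-hand side therefore vanishes for every admissible $X$. Taking $\tau=0$ and $X(\xi_0)$ arbitrary gives $\nabla\Phi(\xi_0)=0$. ∎

## 7. Proof of Theorem B

We use the $C^0$-theory of Druet–Hebey–Robert [6]. It applies when $h_k\to h_0$ in a Hölder norm, $\Delta_g+h_0$ is coercive, and the positive solutions $u_k\rightharpoonup u_0$ blow up with bounded energy. Along a subsequence, it gives finitely many convergent sequences of points $x_i$ and scales $\mu_i\to0$ such that
$$C^{-1}\sum_iU_i\le u_k\le C\Big(u_0+\sum_iU_i\Big)\quad\text{on }M.\tag{7.1}$$
The blow-up points of this subsequence are exactly the limits of the $x_i$.

**The case $n=4,5$.** By (K2), $u_0\equiv0$. Pass to a subsequence along which $\mu_1$ is the largest scale, and let $\xi_0=\lim x_1$. On a small ball $D$ about $\xi_0$, the bubbles concentrating elsewhere are $O(\mu_1^m)=O(U_1)$. Also $\int_Du_k^2\ge c\int_DU_1^2\ge c\mu_1^2\ell$.

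Proposition 6.1 therefore applies with $w=u_k$, $\Phi_k=\varphi_{h_k}$ and $R_k=0$. It gives (1.1).

**The case $n\ge6$.** Let $\xi_0$ be any blow-up point. Let $S$ be the sum of those $U_i$ with $x_i\to\xi_0$, and let $\mu$ be the largest of their scales. By (7.1), $u_k\le A(1+S)$ on a fixed neighbourhood of $\xi_0$, for some constant $A$. Put $C_1=\sup_k\|h_k\|_\infty+p(2A)^{p-1}$.

Choose $\rho$ so small that the ball $D'=B_\rho(\xi_0)$ lies in this neighbourhood and the following hold:

- $\Delta_g-C_1$ is coercive on $D'$ with Dirichlet conditions;
- $b=2A\big(2-\rho^{-2}\operatorname{dist}(\xi_0,\cdot)^2\big)$ satisfies $(\Delta_g+h_k)b\ge b^p$ on $D'$ for all $k$.

For large $k$ we have $u_k\le2A=b$ on $\partial D'$. Monotone iteration from $0$, with the supersolutions $u_k$ and $b$, gives $v_k$ such that
$$(\Delta_g+h_k)v_k=v_k^p\ \text{ in }D',\qquad v_k=u_k\ \text{ on }\partial D',\qquad0<v_k\le\min(u_k,4A).$$

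Put $w=u_k-v_k$. By (7.1), $w\ge c\mu^{-m}$ on a ball of radius $\mu$ about one of the centres. Hence $w>0$ in $D'$ by the strong maximum principle, and $\int_Dw^2\ge c\mu^2$ for $D=B_{\rho/2}(\xi_0)$.

Where $S\ge1$ we have $u_k^p\le CS^p$. Where $S\le1$ we have $u_k^p-v_k^p\le p(2A)^{p-1}w$. Thus $(\Delta_g-C_1)w\le CS^p$ in $D'$, with $w=0$ on $\partial D'$. Green's representation gives
$$w(x)\le C\int_{D'}\operatorname{dist}(x,\cdot)^{2-n}S^p\le CS(x).$$
In particular $w\to0$ in $L^2(D')$, so $v_k\to u_0$ in $L^2(D')$. Interior estimates give $v_k\to u_0$ in $C^1(\overline D)$. Together with Harnack's inequality, they also give $|\nabla v_k|\le Cv_k$ on $D$.

If $n=6$, then $p=2$ and
$$L_gw+(\varphi_{h_k}-2v_k)w=w^2 .$$
Proposition 6.1 applies with $\Phi=\varphi_{h_0}-2u_0$ and $R_k=0$.

If $n\ge7$, take $\Phi_k=\varphi_{h_k}$ and $R_k(x,t)=(v_k+t)^p-v_k^p-t^p$. Since $1<p<2$,
$$0\le(s+s')^{p-1}-s^{p-1}\le\min\big((s')^{p-1},\,s^{p-2}s'\big)\qquad(s,s'>0).$$
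With $v_k\le4A$ and $|\nabla v_k|\le Cv_k$, this gives
$$|\partial_tR_k|\le C\min(1,t^{p-2}),\qquad|R_k|+|\nabla_xR_k|\le C\min(t,t^{p-1}).$$
As $p-2\le-1/(n-2)$, Proposition 6.1 applies with $\Phi=\varphi_{h_0}$.

In both cases (1.1) holds at $\xi_0$. ∎
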